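\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}{Problem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Positive scalar and $Q$ curvature]{Positive scalar and $Q$ curvature in dimension three, and conformal classes without constant $Q$ curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact three manifold with positive scalar curvature and positive total $Q$ curvature has a conformal metric whose scalar and $Q$ curvature are both positive. This extends a theorem of Gursky--Hang--Lin and Li to the last remaining dimension. It also yields the Sobolev inequality for the Paneitz operator on these manifolds. In every dimension at least five, we construct conformal classes with positive Yamabe invariant which contain no metric of constant $Q$ curvature, and for which the three invariants of Gursky--Hang--Lin are distinct.
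\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,g)$ is a smooth compact connected Riemannian manifold without boundary, of dimension $n\geq3$. We write $[g]$ for its conformal class, $\mu$ for its measure, and $L=-\frac{4(n-1)}{n-2}\Delta+R$ for the conformal Laplacian. The class $[g]$ contains a metric of positive scalar curvature exactly when the Yamabe invariant $Y(M,g)$ is positive (see \cite{LP}). This paper concerns the fourth order counterpart of that fact.

Let $J=\frac{R}{2(n-1)}$ and $A=\frac1{n-2}(Rc-Jg)$. The $Q$ curvature and the Paneitz operator (\cite{B,P}) are
\begin{align}
Q&=-\Delta J-2|A|^2+\frac n2J^2,\label{Q}\\
Pu&=\Delta^2u+\operatorname{div}\big(4A(\nabla u,\cdot)-(n-2)J\,du\big)+\frac{n-4}2Qu.
\end{align}
For $n\neq4$ and $\widetilde g=u^{\frac4{n-4}}g$ we have
\begin{equation}\label{cov}
\widetilde P\varphi=u^{-\frac{n+4}{n-4}}P(u\varphi),\qquad \widetilde Q=\frac2{n-4}u^{-\frac{n+4}{n-4}}Pu.
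\end{equation}
The form $E(u,v)=\int_MPu\cdot v\,d\mu$ extends to $H^2(M)$, and we put $E(u)=E(u,u)$. Following \cite{GHL}, set
\begin{equation}
Y_4^+(M,g)=\inf_{\widetilde g\in[g]}\frac{\frac{n-4}2\int_M\widetilde Q\,d\widetilde\mu}{\widetilde\mu(M)^{\frac{n-4}n}},\qquad
Y_4^*(M,g)=\inf_{\substack{\widetilde g\in[g]\\ \widetilde R>0}}\frac{\frac{n-4}2\int_M\widetilde Q\,d\widetilde\mu}{\widetilde\mu(M)^{\frac{n-4}n}},
\end{equation}
the latter when $Y(M,g)>0$. The factor $\frac{n-4}2$ is kept inside the infimum, so that for $n=3$ the number $Y_4^+$ is the invariant studied in \cite{HY1,YZ}. For $n\geq5$ there is also
\[
Y_4(M,g)=\inf_{u\in H^2(M)\setminus\{0\}}E(u)\big/\|u\|_{L^{\frac{2n}{n-4}}}^2,
\]
and $Y_4\leq Y_4^+\leq Y_4^*$.

Gursky, Hang and Lin \cite{GHL} proved for $n\geq6$ that if $Y>0$ and $Y_4^*>0$, then some conformal metric has positive scalar and $Q$ curvature. They deduced that $Y_4=Y_4^+=Y_4^*$, and that this value is attained by a metric of constant $Q$ curvature (see also \cite{GM}). Li \cite{Li} recently proved the same for all $n\geq5$. Hang \cite{H} then showed that, for $n\geq5$ and $Y>0$, there is always a conformal metric with $\widetilde R>0$ whose $Q$ curvature has everywhere the sign of $Y_4$. In dimension four the corresponding positivity condition is $Y>0$ and $\int_MQ\,d\mu>0$ (see \cite{CGY}). Two questions are left by these works.

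\begin{problem}\label{pr1}
Does the theorem of Gursky, Hang and Lin hold in dimension three?
\end{problem}

\begin{problem}\label{pr2}
Let $n\geq5$ and $Y(M,g)>0$. With no assumption on the sign of $Y_4^*$, is it true that $Y_4=Y_4^+=Y_4^*$, and that $[g]$ contains a metric of constant $Q$ curvature?
\end{problem}

We answer both. The first answer is yes.

\begin{theorem}\label{thm1}
Let $n\geq3$, $n\neq4$. If $Y(M,g)>0$ and $(n-4)Y_4^*(M,g)>0$, then $[g]$ contains a metric with $\widetilde R>0$ and $\widetilde Q>0$.
\end{theorem}

The cases $n\geq5$ are \cite[Theorem 1.1]{GHL} and \cite[Theorem 1.1]{Li}, and we do not reprove them. The new case $n=3$ says that \emph{a single metric with $R>0$ and $\int_MQ\,d\mu>0$ can be conformally deformed so that $R>0$ and $Q>0$ pointwise}. Results of this type for the second order quantity $\sigma_2(A)$ are due to Catino--Djadli \cite{CD} and Ge--Lin--Wang \cite{GLW}.

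Recall from \cite{HY1} that a three manifold satisfies \emph{condition NN} if $E(u)\geq0$ for every $u\in H^2(M)$ which vanishes at some point. Let $\lambda_1(P)\leq\lambda_2(P)\leq\cdots$ be the eigenvalues of $P$.

\begin{corollary}\label{cor1}
For $n=3$ and $Y(M,g)>0$, the following are equivalent.
\begin{enumerate}
\item $\lambda_1(P)<0$ and condition NN holds.
\item $-\infty<Y_4^+(M,g)<0$.
\item $Y_4^*(M,g)<0$.
\item Some $\widetilde g\in[g]$ has $\widetilde Q\geq0$, $\widetilde Q\not\equiv0$.
\item Some $\widetilde g\in[g]$ has $\widetilde R>0$ and $\widetilde Q>0$.
\end{enumerate}
Moreover every metric as in (4) has positive scalar curvature.
\end{corollary}

\begin{corollary}\label{cor2}
If $n=3$, $Y(M,g)>0$ and $Y_4^*(M,g)<0$, then
\[
\lambda_1(P)<0<\lambda_2(P),\qquad Y_4^+(M,g)=Y_4^*(M,g)>-\infty,
\]
and the infimum is attained by a metric with positive scalar curvature and constant positive $Q$ curvature.
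\end{corollary}

Finiteness of $Y_4^+$ is the Sobolev inequality $E(u)\|u^{-1}\|_{L^6}^2\geq-C$ for $u>0$. It was known, for example, for the round sphere \cite{YZ}, the Berger spheres \cite{HY1}, and metrics near the round one (see \cite{HY4,HY5}). For three manifolds with $Y>0$ and $Q>0$, Hang and Yang \cite{HY2,HY3} proved that $\ker P=0$ and that a metric of constant $Q$ curvature exists. They left open whether the Sobolev inequality, condition NN, or $\lambda_2(P)>0$ must hold (see \cite{HY5}). By the corollaries, all three do.

Condition NN cannot be omitted from (1).

\begin{proposition}\label{ex}
There is a compact three manifold with $Y>0$ and $\lambda_1(P)<0$ on which condition NN fails. In particular it has no conformal metric of positive $Q$ curvature.
\end{proposition}

The answer to Problem \ref{pr2} is yes when $Y_4^*\geq0$, by the results quoted above. In general it is no, and counterexamples are dense.

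\begin{theorem}\label{thm2}
Let $(M,g)$ be arbitrary, with $n\geq5$. There are smooth metrics $g_k$, with $g_k\to g$ in $C^1$ and $R_{g_k}\to R_g$ uniformly, such that no metric in $[g_k]$ has constant $Q$ curvature. If $Y(M,g)>0$, then in addition $Y(M,g_k)>0$ and
\begin{equation}\label{strict}
Y_4(M,g_k)<Y_4^+(M,g_k)<Y_4^*(M,g_k)<0.
\end{equation}
\end{theorem}

Thus the constant $Q$ curvature problem can be unsolvable even for metrics on $S^n$ with almost constant positive scalar curvature. For negative Yamabe invariant, an example in which $Q$ cannot even be given a sign is quoted in \cite{H}. By the main result of \cite{H}, that obstruction never occurs when $Y>0$.

We now describe the proofs. For Theorem \ref{thm1} we minimize $E$ over the conformal factors of nonnegative scalar curvature. These form a convex cone, a fact which also underlies \cite[Lemma 3.1]{Li}. Passing to the scalar flat metric defined by the Green's function of $L$, as in \cite{HY2}, shows that the minimizer has no zero. The main point is that the Lagrange multiplier of the constraint $\widetilde R\geq0$ vanishes. This is a variational form of the maximum principle for $J$ used in \cite{GM}; for another variational problem on this cone see \cite{GWW}. The minimizer is then an interior point, and so it controls $E$ on all of $H^2(M)$.

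For Theorem \ref{thm2} we find a potential $V>0$ for which $(P-V)u=-u^{\frac{n+4}{n-4}}$ has no positive solution. We then obtain $P-V$ as a limit of Paneitz operators of rapidly oscillating metrics. This last step is in the spirit of high frequency limits in general relativity \cite{Bu}.

One question which we do not settle is whether, for $n=3$ and $Y>0$, the inequality $Y_4^+<0$ alone implies $Y_4^*<0$.

\section{The cone of nonnegative scalar curvature}\label{sec2}

In this section and the next, $n=3$ and $Y(M,g)>0$. The statements to be proved are conformally invariant, so we assume $J>0$. Recall that $H^2(M)$ is an algebra contained in $C^{1/2}(M)\cap W^{1,6}(M)$, and that by interpolation
\begin{equation}\label{coer}
E(u)\geq C^{-1}\|u\|_{H^2}^2-C\|u\|_{L^1}^2.
\end{equation}
Put $\mathcal L=\frac14L=-2\Delta+J$. For $\widetilde g=u^{-4}g$,
\begin{equation}\label{J}
\widetilde J=u^5\mathcal L(u^{-1})=u^3\big(2\Delta u+Ju-4u^{-1}|\nabla u|^2\big),\qquad\widetilde Q=-2u^7Pu.
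\end{equation}
Let $\mathcal C$ be the set of smooth positive $u$ with $\widetilde J>0$. Then $Y_4^*$ and $Y_4^+$ are the infima of
\[
I(u)=E(u)\|u^{-1}\|_{L^6}^2
\]
over $\mathcal C$ and over all positive $u\in H^2(M)$ respectively. Let $\mathcal K$ be the set of nonnegative $u\in H^2(M)$ such that
\begin{equation}\label{K}
2\Delta u+Ju\geq4u^{-1}|\nabla u|^2\quad\text{a.e. on }\{u>0\}.
\end{equation}

\begin{lemma}\label{cone}
$\mathcal K$ is a closed convex cone in $H^2(M)$, and $\mathcal C$ is dense in it.
\end{lemma}

\begin{proof}
Both $\nabla u$ and $\Delta u$ vanish a.e. on $\{u=0\}$. Hence for $u\geq0$, (\ref{K}) holds if and only if
\[
2\Delta u+Ju-8\langle X,\nabla u\rangle+4|X|^2u\geq0\quad\text{a.e.}
\]
for every smooth vector field $X$. These conditions are closed and linear in $u$, which proves the first claim.

Since $1\in\mathcal K$, any $u\in\mathcal K$ is the limit of the positive elements $u+\varepsilon\in\mathcal K$. If $u\in\mathcal K$ is positive, approximate $\mathcal L(u^{-1})\geq0$ in $L^2$ by smooth positive functions $h_i$. Then $1/\mathcal L^{-1}h_i$ lies in $\mathcal C$ and tends to $u$ in $H^2$.
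\end{proof}

\begin{lemma}\label{zero}
If $u\in\mathcal K$ and $u(p)=0$ for some $p$, then $E(u)\geq0$. If moreover $E(u)=0$ and $u\not\equiv0$, then $(M,g)$ is conformal to the round sphere.
\end{lemma}

\begin{proof}
Let $G=G_p$ be the Green's function of $L$ with pole $p$, and $r=d(p,\cdot)$. We have the standard bounds
\begin{equation}\label{G}
G\geq C^{-1}r^{-1},\qquad|D^jG|\leq Cr^{-1-j}\quad(0\leq j\leq2),
\end{equation}
with $C$ independent of $p$. The metric $\widehat g=G^4g$ on $M\setminus\{p\}$ is scalar flat, and $|\widehat A|_g\leq Cr^{-2}$. For $v\in C_c^\infty(M\setminus\{p\})$ and $w=Gv$, (\ref{cov}) gives
\begin{equation}\label{flat}
E(v)=\int_{M\setminus\{p\}}\Big((\widehat\Delta w)^2-4\widehat A(\widehat\nabla w,\widehat\nabla w)+|\widehat A|_{\widehat g}^2w^2\Big)d\widehat\mu.
\end{equation}
Written with respect to $d\mu$, each term on the right is a quadratic form with bounded coefficients in $(D^2v,r^{-1}\nabla v,r^{-2}v)$. By Hardy's inequalities, the $L^2$ norm of this triple is at most $C\|v\|_{H^2}$ for such $v$. Also $C_c^\infty(M\setminus\{p\})$ is dense in $\{v\in H^2:v(p)=0\}$, because the only elements of $H^{-2}$ supported at $p$ are multiples of $\delta_p$. So (\ref{flat}) holds for $v=u$.

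On $\{u>0\}$, (\ref{K}) says $L(u^{-1})\geq0$. By conformal covariance $\widehat\Delta(w^{-1})\leq0$ there, that is,
\[
\widehat\Delta w\geq2w^{-1}|\widehat\nabla w|^2,
\]
with norms now taken in $\widehat g$. Since $\widehat A$ is trace free,
\[
4\widehat A(\widehat\nabla w,\widehat\nabla w)\leq4\sqrt{\tfrac23}\,|\widehat A||\widehat\nabla w|^2\leq|\widehat A|^2w^2+\tfrac83w^{-2}|\widehat\nabla w|^4\leq|\widehat A|^2w^2+\tfrac23(\widehat\Delta w)^2.
\]
The integrand in (\ref{flat}) vanishes a.e. on $\{u=0\}$. Therefore $E(u)\geq\frac13\int(\widehat\Delta w)^2d\widehat\mu\geq0$.

If $E(u)=0$, then $\widehat\Delta w=0$ and so $\widehat\nabla w=0$ a.e. When $u\not\equiv0$, $w$ is a nonzero constant, and (\ref{flat}) gives $\widehat A=0$. Then $\widehat g$ is complete and flat with Euclidean volume growth, so it is isometric to $\mathbb R^3$. Hence $M$ is simply connected and locally conformally flat, and is conformal to $S^3$.
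\end{proof}

\section{Minimization on the cone}

The next proposition and (\ref{J}) prove Theorem \ref{thm1} for $n=3$.

\begin{proposition}\label{main}
Assume $Y_4^*(M,g)<0$. For every smooth positive function $f$ there are $u\in\mathcal C$ and $m>0$ such that $\int_Mfu\,d\mu=1$, $Pu=-mf$, and
\begin{equation}\label{lor}
E(v)\geq-m\Big(\int_Mfv\,d\mu\Big)^2\quad\text{for all }v\in H^2(M).
\end{equation}
\end{proposition}

\begin{proof}
By (\ref{coer}), Lemma \ref{cone} and weak lower semicontinuity, $E$ attains its minimum on $\{v\in\mathcal K:\int fv\,d\mu=1\}$ at some $u$. By assumption $E(u)=-m<0$, so $u>0$ by Lemma \ref{zero}. The functional
\[
F(v)=E(v)+m\Big(\int_Mfv\,d\mu\Big)^2
\]
is nonnegative on $\mathcal K$ and vanishes at $u$.

Let $h=\mathcal L(u^{-1})$, a nonnegative function in $L^2$. Since $\mathcal L:H^2\to L^2$ is an isomorphism, there is a unique $\nu\in L^2$ with
\begin{equation}\label{nu}
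\int_M\nu\,\mathcal L\eta\,d\mu=-E(u,u^2\eta)-m\int_Mfu^2\eta\,d\mu\quad\text{for all }\eta\in H^2.
\end{equation}
If $k\in L^2$ and $k\geq-h$, then $v_t=(u^{-1}+t\mathcal L^{-1}k)^{-1}$ belongs to $\mathcal K$ for small $t\geq0$. Hence
\[
0\leq\frac d{dt}\Big|_{t=0}F(v_t)=2\int_M\nu k\,d\mu.
\]
Taking first $k\geq0$ and then $k=-h$, we find
\begin{equation}\label{comp}
\nu\geq0,\qquad\nu h=0\quad\text{a.e.}
\end{equation}

We claim that $\nu=0$. For a smooth metric $\widetilde g=u^{-4}g$, (\ref{Q}) can be written as
\[
\widetilde{\mathcal L}\widetilde J+2\widetilde J^2=2\widetilde Q+4|\widetilde A|_{\widetilde g}^2.
\]
Here $\widetilde J=u^5h$ and $\widetilde{\mathcal L}\widetilde J=u^5\mathcal L(u^4h)$. Dividing by $u^5$ and integrating against $\eta\in H^2$ gives
\begin{equation}\label{weak}
\int_Mu^4h\,(\mathcal L+2uh)\eta\,d\mu=-4E(u,u^2\eta)+4\int_Mu^3|\widetilde A|_g^2\,\eta\,d\mu,
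\end{equation}
where $\widetilde A=A+2u^{-1}D^2u+2u^{-2}(du\otimes du-|\nabla u|^2g)$. Both $h$ and $\widetilde A$ depend continuously, in $L^2$, on the positive function $u\in H^2$. So (\ref{weak}) holds for our minimizer.

Multiplication by $2uh$ is compact from $H^2$ to $L^2$, and $\mathcal L+2uh$ has a positive quadratic form. Thus there is $\eta\in H^2$ with $(\mathcal L+2uh)\eta=\nu$. Testing this equation with the negative part of $\eta$ shows $\eta\geq0$. For this $\eta$, (\ref{comp}) shows that the left side of (\ref{weak}) is zero and that the left side of (\ref{nu}) is $\int\nu^2d\mu$. Combining the two identities,
\[
0=\int_M\nu^2d\mu+m\int_Mfu^2\eta\,d\mu+\int_Mu^3|\widetilde A|_g^2\,\eta\,d\mu.
\]
All three terms are nonnegative, and the claim follows.

Now (\ref{nu}) says $Pu=-mf$. So $u$ is smooth, $\widetilde Q>0$ and $\widetilde J\geq0$. At a zero of $\widetilde J$ we would have $\widetilde\Delta\widetilde J\geq0$, and hence $\widetilde Q\leq0$ by (\ref{Q}). Therefore $u\in\mathcal C$.

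Finally, for smooth $v$ and small $t$ we have $u+tv\in\mathcal C$, and so $0\leq F(u+tv)=t^2F(v)$. By density this proves (\ref{lor}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Since $E$ takes a negative value, $\lambda_1(P)<0$. By (\ref{lor}), $E\geq0$ on a hyperplane, so $\lambda_2(P)\geq0$. The range of $P$ contains every smooth positive function, so $\ker P=0$ and $\lambda_2(P)>0$.

Given a smooth $v>0$, apply Proposition \ref{main} with $f=v^{-7}$. Since $v^{-6}=(fu)^{6/7}(u^{-6})^{1/7}$, H\"older's inequality gives $(\int v^{-6}d\mu)^7\leq\int u^{-6}d\mu$. By (\ref{lor}),
\[
I(v)\geq-m\Big(\int_Mv^{-6}d\mu\Big)^{7/3}\geq-m\Big(\int_Mu^{-6}d\mu\Big)^{1/3}=I(u)\geq Y_4^*.
\]
Hence $Y_4^+=Y_4^*$.

On the standard $S^3$, $Y_4^+$ is attained by the round metric \cite{YZ}. In any other conformal class, take $u_i\in\mathcal C$ with $\int u_i\,d\mu=1$, $E(u_i)<0$ and $I(u_i)\to Y_4^*\in[-\infty,0)$. By (\ref{coer}), a subsequence converges weakly in $H^2$ and uniformly to a nonzero $u\in\mathcal K$ with $E(u)\leq0$. Lemma \ref{zero} gives $u>0$. So $I(u)\leq Y_4^*=Y_4^+$, and $u$ minimizes $I$ among all positive functions. Thus $Pu=-cu^{-7}$ with $c>0$, and $u$ is smooth. As above, $\widetilde Q>0$ and $\widetilde J\geq0$ imply $\widetilde J>0$.
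\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
We have shown that (3) implies (2) and (5). Clearly (5) implies (4).

(3)$\Rightarrow$(1). If $v\in H^2$ changes sign, there is a smooth $f>0$ with $\int fv\,d\mu=0$, and (\ref{lor}) gives $E(v)\geq0$. If $v\not\equiv0$ has a zero and does not change sign, apply this to $|v|-\varepsilon$ and let $\varepsilon\to0$.

(1)$\Rightarrow$(4). A first eigenfunction $u$ has negative energy, so it has no zero. Taking $u>0$ we get $Pu<0$.

(2)$\Rightarrow$(4). By (\ref{coer}), $E$ attains a negative minimum on $\{v\geq0:\int v\,d\mu=1\}$, say at $u$. If $u(p)=0$, then $u\leq Cd(p,\cdot)^{1/2}$, so $I(u+\varepsilon)\to-\infty$ as $\varepsilon\to0$. This contradicts (2). Hence $u>0$, and $Pu$ is a negative constant.

(4)$\Rightarrow$(3). Here we adapt the use of the Hang--Yang identity in \cite{HY5,Li}. In dimension three that identity \cite{HY2} states that $H_p=(256\pi^2G_p)^{-1}$ satisfies
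\[
PH_p=-\delta_p+\Gamma_p,\qquad\Gamma_p=H_p\,|Rc_{G_p^4g}|_g^2\in L^1(M).
\]
By (\ref{G}) the functions $H_p$ are bounded in $H^2$. They satisfy (\ref{K}) with equality, so they lie in $\mathcal K$.

Let $v^{-4}g$ be a metric as in (4), so that $Pv=-f_0$ with $f_0\geq0$, $f_0\not\equiv0$. The function $p\mapsto\int H_pf_0\,d\mu$ is continuous and positive. Hence for some $\theta<1$ and all $p$,
\[
\int_M\Gamma_pv\,d\mu=v(p)-\int_MH_pf_0\,d\mu\leq\theta v(p).
\]
So the positive operator $Tf=\int_M\Gamma_pf(p)\,d\mu(p)$ has norm at most $\theta$ on $L^1(v\,d\mu)$. Put
\[
f=\sum_{k\geq0}T^kf_0,\qquad u=\int_MH_pf(p)\,d\mu(p).
\]
Then $u>0$, $u\in\mathcal K$ by Lemma \ref{cone}, and $Pu=-f+Tf=-f_0$. Thus $E(u)<0$, and (3) follows from the density of $\mathcal C$ in $\mathcal K$.

Lastly, Corollary \ref{cor2} now gives $\ker P=0$, so $v=u\in\mathcal K$. The metric $v^{-4}g$ therefore has $\widetilde J\geq0$ and $-\widetilde\Delta\widetilde J+\frac32\widetilde J^2\geq\widetilde Q$. The strong maximum principle gives $\widetilde J>0$.
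\end{proof}

\section{A potential with no positive solution}

In this section and the next, $n\geq5$ and $q=\frac{n+4}{n-4}$.

\begin{proposition}\label{pot}
For every $\beta_0>0$ there is a smooth function $V\geq\beta_0$ with the following property. If $\kappa\geq0$ and $u\in H^2(M)$ is a nonnegative weak solution of
\begin{equation}\label{lim}
Pu-Vu+\kappa u^q=0,
\end{equation}
then $u=0$.
\end{proposition}

Write $P_0=P-\beta_0$ and $V=\beta_0+V_1$. We will bound $\kappa u^{q-1}$ from above, and then contradict (\ref{lim}) with a test function. Constants $C$ depend only on $(M,g)$ and $\beta_0$.

Let $\Delta_0$ be the Euclidean Laplacian. For small $r=d(x,\cdot)>0$, normal coordinates give
\begin{equation}\label{rad}
|P_0F(r)-\Delta_0^2F(r)|\leq C\sum_{j=0}^3r^{j-2}|F^{(j)}(r)|.
\end{equation}
Fix a smooth cutoff $0\leq\chi\leq1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $s$ let $K_s(x,y)=\chi(r/s)r^{4-n}$, where $r=d(x,y)$. Then
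\[
P_0K_s(x,\cdot)=c_n\delta_x-\theta_s(x,\cdot),\qquad c_n=2(n-2)(n-4)|S^{n-1}|.
\]
The kernel $\theta_s$ is smooth off the diagonal and vanishes for $r\geq2s$. By (\ref{rad}),
\begin{equation}\label{theta}
\theta_s=s^{-n}\vartheta(r/s)+O(r^{2-n}),
\end{equation}
where $\vartheta=-\Delta_0^2(\chi r^{4-n})$ for $r>0$. This function is supported in $[1,2]$ and has integral $c_n$ over $\mathbb R^n$.

\begin{lemma}\label{apriori}
There are $s_0,C_0>0$ such that the following holds. Suppose $s\leq s_0$, and $V_1\geq0$ is smooth with
\begin{equation}\label{kato}
\sup_x\int_{B_{4s}(x)}d(x,y)^{4-n}V_1(y)\,d\mu(y)\leq\frac{c_n}2.
\end{equation}
Then every nonnegative weak solution $u\in H^2$ of (\ref{lim}) with $\kappa\geq0$ satisfies $\kappa u^{q-1}\leq C_0s^{-4}$.
\end{lemma}

\begin{proof}
For $t\in\{s,2s\}$ and almost every $x$,
\begin{equation}\label{rep}
c_nu(x)+\kappa\int_MK_t(x,\cdot)u^qd\mu=\int_M\big(K_t(x,\cdot)V_1+\theta_t(x,\cdot)\big)u\,d\mu.
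\end{equation}
The second term is nonnegative, so $u(x)$ is at most a constant multiple of $\int d(x,\cdot)^{2-n}u\,d\mu$. Finitely many iterations show that $u$ is bounded. Hence $u$ is continuous and (\ref{rep}) holds everywhere.

Let $m=\max u=u(x)$, and assume $m>0$. With $t=s$ we get
\[
c_nm\leq\frac{c_n}2m+Cs^2m+Cs^{-n}\int_{B_{2s}(x)}u\,d\mu.
\]
So for small $s_0$, the mean of $u$ on $B_{2s}(x)$ is at least $m/C$. With $t=2s$ we get $\kappa s^{4-n}\int_{B_{2s}(x)}u^qd\mu\leq Cm$. Jensen's inequality now gives $\kappa s^4m^q\leq Cm$.
\end{proof}

The test function is built from a Euclidean model. Put $a=\frac{2n-7}4$, and write $t^-=\max\{-t,0\}$.

\begin{lemma}\label{model}
For all small $\delta>0$ there are a number $\ell\in[\frac12,1]$ and radial functions $\Psi\in C^{3,1}(\mathbb R^n)$, $U\in C^\infty(\mathbb R^n)$ such that, with $C$ independent of $\delta$,
\begin{enumerate}
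\item $0\leq U\leq C\delta^{-3}$, and $U$ is supported in $\{|r-1|\leq C\delta\}$;
\item $\Psi=\ell-ar^{4-n}-r^{\frac72-n}+ar^{2-n}\geq C^{-1}$ for $r\geq2$;
\item $\Delta_0^2\Psi-U\Psi-\delta^{-3}\Psi^-\geq C^{-1}$ a.e. on $\{r\leq2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $r\geq1$ let $\Psi_0=1-ar^{4-n}-r^{\frac72-n}+ar^{2-n}$. Then $\Psi_0(1)=0$, and
\[
r^{n-1}\Psi_0'=a(n-4)r^2+(n-\tfrac72)r^{3/2}-a(n-2)
\]
vanishes at $1$ and has positive derivative. Also
\begin{equation}\label{bih}
\Delta_0^2\Psi_0=\tfrac34(n-\tfrac72)(n-\tfrac32)r^{-n-\frac12}\quad\text{for }r>1.
\end{equation}
For $r\leq1$ let $\Psi_0=\frac18\Psi_0''(1^+)(1-r^2)^2$. Then $\Psi_0$ is $C^2$. On $\{r\leq2\}$ it is comparable to $(r-1)^2$, and $\Delta_0^2\Psi_0\geq c>0$ there for $r\neq1$. Set
\[
\Psi=\Psi_0+b\,\chi(|r-1|/\delta)\,|r-1|^3-N\delta^2,\qquad\ell=1-N\delta^2.
\]
Here $b=b(n)$ cancels the jump of the third derivative at $r=1$, and $N=N(n)$ is so large that $\Psi\leq-\delta^2$ on $S=\{|r-1|\leq2\delta\}$. Then (2) holds, and $|\Delta_0^2\Psi|\leq C_1\delta^{-1}$ a.e. on $S$, with $C_1=C_1(n)$.

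Choose a smooth radial $U$, with $0\leq U\leq(C_1+2)\delta^{-3}$, which equals $(C_1+2)\delta^{-3}$ on $\{\Psi\leq0\}$ and is supported in $\{\Psi<\delta^4\}$. This gives (1). The left side of (3) is at least $\delta^{-1}$ on $S$, and at least $c-(C_1+2)\delta$ on the rest of $\{r\leq2\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pot}]
Define $\beta$ by $\frac12c_n\beta=\max|P_01|+2$. We use three small parameters $\delta,\rho,h$, chosen in this order.

Let $\{x_i\}$ be a maximal $h$-separated set in $M$, and $r_i=d(x_i,\cdot)$. Partition $M$ into measurable sets $D_i$ with $B_{h/2}(x_i)\subset D_i\subset\overline B_h(x_i)$. Define $\varepsilon_i$ by $a\varepsilon_i^{n-4}=\beta\mu(D_i)$. All $\varepsilon_i$ are comparable to $\varepsilon=h^{\frac n{n-4}}$, and $\varepsilon/h\to0$ as $h\to0$. Set
\begin{gather*}
V_1=\sum_i\varepsilon_i^{-4}U(r_i/\varepsilon_i),\qquad W=\delta^{-3}\big(\max_i\varepsilon_i\big)^{-4},\\
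\psi=\ell-\sum_i\varphi_i,\qquad\varphi_i=\chi(r_i/\rho)\big(\ell-\Psi(r_i/\varepsilon_i)\big).
\end{gather*}

\emph{Step 1: every nonnegative solution satisfies $\kappa u^{q-1}\leq W$.} We have $V_1\leq C\delta^{-3}\varepsilon^{-4}$. A ball of radius $t\leq4\varepsilon$ meets at most one of the shells which support $V_1$, and does so in a set of measure at most $C\delta\varepsilon t^{n-1}$. Take $s=\delta^{7/10}\varepsilon$. Summing over dyadic annuli, the integral in (\ref{kato}) is at most
\[
C\delta^{-2}(s/\varepsilon)^3=C\delta^{1/10}.
\]
Also $C_0s^{-4}\leq C\delta^{1/5}W$. We fix $\delta$ so small that (\ref{kato}) holds and $C_0s^{-4}\leq W$, and apply Lemma \ref{apriori}.

\emph{Step 2: for suitable $\rho$ and $h$,}
\begin{equation}\label{test}
P_0\psi-V_1\psi-W\psi^->0\quad\text{a.e.}
\end{equation}
Let $y\in M$, and let $x_j$ be a nearest point of the net. At $y$ we have $r_j\leq h$, and $r_i\geq h/2>2\varepsilon_i$ for $i\neq j$. Near $y$,
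\[
\psi=\Psi(r_j/\varepsilon_j)-\omega,\qquad\omega=\sum_{i\neq j}\varphi_i.
\]
Since $\varepsilon^{n-4}=h^n$, comparison with an integral gives
\begin{equation}\label{om1}
|\omega(y)|\leq Ch^n\sum_{i\neq j,\ r_i\leq2\rho}r_i^{4-n}\leq C\rho^4.
\end{equation}
For $i\neq j$, Lemma \ref{model}(2) shows that near $y$
\[
\varphi_i=\beta\mu(D_i)K_\rho(x_i,\cdot)+e_i,\qquad|P_0e_i|\leq C\varepsilon^{n-\frac72}r_i^{-n-\frac12}.
\]
The sum of these errors is at most $C\varepsilon^{n-\frac72}h^{-n-\frac12}=C(\varepsilon/h)^{1/2}$. Therefore, as $h\to0$,
\[
-P_0\omega(y)=\beta\sum_{i\neq j}\mu(D_i)\theta_\rho(x_i,y)+o(1)=\beta\int_M\theta_\rho(x,y)\,d\mu(x)+o(1).
\]
The Riemann sums converge uniformly in $y$: the kernel is continuous off the diagonal, and for $h\leq t<\rho$ the terms with $r_i\leq t$ contribute $O(t^2)$. By (\ref{theta}) the integral is $c_n+O(\rho^2)$. So for $\rho$ small, and then $h$ small,
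\begin{equation}\label{om2}
-P_0\omega(y)\geq\tfrac12c_n\beta=\max|P_01|+2.
\end{equation}

Suppose first that $r_j\geq2\varepsilon_j$. Then $V_1(y)=0$, and $\psi(y)>0$ by (\ref{om1}) if $\rho$ is small. From (\ref{rad}), (\ref{bih}) and (\ref{om2}),
\[
P_0\psi\geq2+C^{-1}\varepsilon^{n-\frac72}r_j^{-n-\frac12}-C\varepsilon^{n-4}r_j^{2-n}.
\]
If $r_j\leq\varepsilon^{1/4}$, the second term dominates the third, since $\varepsilon^{1/2}r_j^{-5/2}\geq\varepsilon^{-1/8}$. Otherwise the third term is $O(\varepsilon^{(3n-14)/4})$, which tends to zero because $n\geq5$. In both cases (\ref{test}) holds for small $h$.

Suppose next that $r_j<2\varepsilon_j$. In normal coordinates rescaled by $\varepsilon_j$, the coefficients of $\varepsilon_j^4P_0$ converge uniformly on $\{r\leq2\}$ to those of $\Delta_0^2$. Moreover $\varepsilon_j^4W\leq\delta^{-3}$. By Lemma \ref{model}(3), (\ref{om1}) and (\ref{om2}),
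\[
\varepsilon_j^4\big(P_0\psi-V_1\psi-W\psi^-\big)\geq C^{-1}-C\delta^{-3}\rho^4-o(1)\quad\text{a.e.}
\]
This is positive for $\rho$ small and then $h$ small, which proves (\ref{test}).

\emph{Step 3.} Test (\ref{lim}) with $\psi\in C^{3,1}(M)$. By Step 1,
\[
0=\int_Mu\big(P_0\psi-V_1\psi+\kappa u^{q-1}\psi\big)d\mu\geq\int_Mu\big(P_0\psi-V_1\psi-W\psi^-\big)d\mu.
\]
Together with (\ref{test}), this forces $u=0$.
\end{proof}

\section{Oscillating metrics and nonexistence}

A subscript $k$ on a geometric quantity refers to the metric $g_k$.

\begin{lemma}\label{osc}
For every smooth $V>0$ there are smooth metrics $g_k$ such that $g_k\to g$ in $C^1$, $R_k\to R$ uniformly, and for all conjugate exponents $\tau,\tau'\in(1,\infty)$,
\begin{equation}\label{conv}
\Big|E_k(u,v)-E(u,v)+\int_MVuv\,d\mu\Big|\leq\frac{C(V,\tau)}k\|u\|_{W^{2,\tau}}\|v\|_{W^{2,\tau'}}.
\end{equation}
\end{lemma}

\begin{proof}
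Cover $M$ by finitely many coordinate balls $O_j$, and choose $\zeta_j\in C_c^\infty(O_j)$ with $\sum\zeta_j^2=1$. Let $\xi_j$ be a nonzero multiple of a coordinate function on $O_j$. Choose the multiples successively so that $|d\xi_j|>|d\xi_i|$ on $\operatorname{supp}\zeta_i\cap\operatorname{supp}\zeta_j$ for $i<j$. Take orthonormal one forms $\alpha_j,\gamma_j$ on $O_j$ orthogonal to $d\xi_j$, and put
\begin{align*}
B_j&=\zeta_j\sqrt{\frac V{n-4}}\,(\alpha_j\otimes\alpha_j-\gamma_j\otimes\gamma_j),\\
g_k&=g+\frac{2(n-2)}{k^2}\sum_j\frac{\cos(k\xi_j)}{|d\xi_j|^2}B_j.
\end{align*}
Then $\|g_k-g\|_{C^i}=O(k^{i-2})$ for $i=0,1,2$. Each $B_j$ is trace free and annihilates $\nabla\xi_j$. So in the coordinate formula for the Ricci tensor, the only change of order one comes from $-\frac12\Delta(g_k-g)$. Uniformly on $M$,
\[
J_k=J+O(k^{-1}),\qquad A_k=A+\sum_j\cos(k\xi_j)B_j+O(k^{-1}).
\]
Since $\frac12\sum|B_j|^2=\frac V{n-4}$, it follows that
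\[
|A_k|^2=|A|^2+\frac V{n-4}+\sum_\xi b_\xi\cos(k\xi)+O(k^{-1}).
\]
Here $\xi$ runs over $\xi_j$, $2\xi_j$ and $\xi_j\pm\xi_i$ with $i<j$. Each $b_\xi$ is smooth and independent of $k$, and $d\xi\neq0$ on its support.

Now write
\begin{multline*}
E_k(u,v)=\int_M\Big[\Delta_ku\,\Delta_kv+\big((n-2)J_kg_k-4A_k\big)(\nabla_ku,\nabla_kv)\\
-\frac{n-4}2J_k\Delta_k(uv)+(n-4)\Big(\frac n4J_k^2-|A_k|^2\Big)uv\Big]d\mu_k.
\end{multline*}
Up to errors of the size allowed in (\ref{conv}), this is $E(u,v)-\int Vuv\,d\mu$ plus terms containing a factor $\cos(k\xi)$. Those terms involve at most first derivatives of $u$ and of $v$. One integration by parts along $\nabla\xi$ gains a factor $k^{-1}$ in each.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Choose $\beta_0>0$ with $(P-\beta_0)1<0$. If $Y(M,g)>0$, fix $u_0>0$ such that $u_0^{\frac4{n-4}}g$ has positive scalar curvature, and require also $E(u_0)<\beta_0\int u_0^2d\mu$. Take $V$ from Proposition \ref{pot} and $g_k$ from Lemma \ref{osc}. We show that $g_k$ has the stated properties for all large $k$.

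\emph{Step 1: for $c>0$, the equation $P_ku=-cu^q$ has no nonzero nonnegative weak solution in $H^2$.} By scaling we may take $c=1$. Suppose $u_k$ are such solutions along a subsequence. By (\ref{conv}) and G\aa rding's inequality,
\[
\|u_k\|_{H^2}^2+\|u_k\|_{L^{q+1}}^{q+1}\leq C(V)\|u_k\|_{L^2}^2.
\]
Hence $t_k=\|u_k\|_{L^2}$ is bounded, and $u_k/t_k$ is bounded in $H^2$. After passing to a subsequence, $t_k^{q-1}\to\kappa\geq0$, and $u_k/t_k\to u$ weakly in $H^2$ and strongly in $L^2\cap L^q$. Then $u\geq0$, $\|u\|_{L^2}=1$, and $u$ solves (\ref{lim}). This contradicts Proposition \ref{pot}.

\emph{Step 2: no metric in $[g_k]$ has constant $Q$ curvature.} Fix $\tau>n$, and $N$ so large that $P-V+N$ is an isomorphism from $W^{2,\tau}$ to $(W^{2,\tau'})^*$. By (\ref{conv}), for large $k$ the equation
\[
(P_k+N)v_k=(P-V+N)1
\]
has a smooth solution, and $v_k\to1$ in $W^{2,\tau}$, hence uniformly. So for large $k$,
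\[
v_k>0,\qquad P_kv_k=(P-V)1+N(1-v_k)<0.
\]
If $u>0$ and $P_ku=cu^q$, then $c\int u^qv_k\,d\mu_k=\int uP_kv_k\,d\mu_k<0$. Thus $c<0$, which Step 1 excludes.

\emph{Step 3: the inequalities (\ref{strict}).} Assume $Y(M,g)>0$. For large $k$ the metric $u_0^{\frac4{n-4}}g_k$ has positive scalar curvature and $E_k(u_0)<0$. So $Y(M,g_k)>0$ and $Y_4^*(M,g_k)<0$. Fix such a $k$; from now on all invariants and norms refer to $g_k$.

By mollification, $Y_4^+$ is the infimum of $E_k(u)/\|u\|_{L^{q+1}}^2$ over nonzero nonnegative $u\in H^2$. A minimizing sequence $w_i$ with $\|w_i\|_{L^{q+1}}=1$ is bounded in $H^2$. Any weak limit $w$ satisfies $w\geq0$, $E_k(w)\leq Y_4^+<0$ and $\|w\|_{L^{q+1}}\leq1$. Hence $w$ is a minimizer. If $Y_4=Y_4^+$, then $w$ is an unconstrained minimizer, and its Euler--Lagrange equation contradicts Step 1.

If $Y_4^+=Y_4^*$, we may take $w_i$ smooth and positive with $L_k\big(w_i^{\frac{n-2}{n-4}}\big)>0$. Along a subsequence these powers converge in $L^1$. So $L_k\big(w^{\frac{n-2}{n-4}}\big)$ is a nonnegative measure, and it is nonzero because $L_k$ is invertible. The Green's function of $L_k$ has a positive lower bound, and therefore so does $w$. All smooth variations of $w$ are then admissible, and we again contradict Step 1.
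\end{proof}

\section{Appendix}

We prove Proposition \ref{ex} by perturbing a scalar flat metric of Nayatani \cite{N}.

The dimension of the limit set of a hyperbolic pair of pants varies continuously and takes all values in $(0,1)$ (see \cite{Mc}). So there is a Fuchsian Schottky group $\Gamma$ whose limit set $\Lambda\subset\mathbb R$ has dimension $\frac12$. It carries the Patterson--Sullivan measure $\nu$, a probability measure with support $\Lambda$ such that $\gamma^*\nu=|\gamma'|^{1/2}\nu$ for $\gamma\in\Gamma$ \cite{S}. Regard $\mathbb R$ as the $x_1$ axis of $\mathbb R^3$, and let $\Gamma$ act on $S^3$ by Poincar\'e extension. Then $M=(S^3\setminus\Lambda)/\Gamma$ is a compact manifold. Put
\[
\phi(x)=\int_\Lambda|x-y|^{-1}d\nu(y),\qquad u=x_3\phi.
\]
Off $\Lambda$ we have $\Delta\phi=0$ and $\Delta^2u=0$; in this section all derivatives are Euclidean. Moreover $\phi\circ\gamma=|\gamma'|^{-1/2}\phi$ and $x_3\circ\gamma=|\gamma'|x_3$. Hence $g=\phi^4|dx|^2$ and $w=\phi u$ descend to $M$. They satisfy $R_g=0$ and $P_gw=0$, and $w$ changes sign.

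Let $h$ be a trace free symmetric tensor supported in a small ball, which we identify with its image in $M$. Set $g_t=\phi^4(|dx|^2+th)$. At the Euclidean metric,
\begin{gather*}
\dot R=h_{ij,ij},\qquad\dot{Rc}_{ij}=\tfrac12(h_{ik,kj}+h_{jk,ki}-\Delta h_{ij}),\\
\dot Q=-\tfrac14\Delta\dot R,\qquad\dot\Delta u=-(h_{ij}u_j)_i.
\end{gather*}
In dimension three the integrand of $E(u)$ is $(\Delta u)^2-4Rc(\nabla u,\nabla u)+\frac54R|\nabla u|^2-\frac12Qu^2$. Conformal covariance and integration by parts give
\begin{equation}\label{var}
\frac d{dt}\Big|_{t=0}\int_MR_{g_t}d\mu_{g_t}=2\int h_{ij}T_{ij}\,dx,\qquad\frac d{dt}\Big|_{t=0}E_{g_t}(w)=\int h_{ij}Z_{ij}\,dx,
\end{equation}
where $T_{ij}=\phi\phi_{ij}-3\phi_i\phi_j$ and
\[
Z_{ij}=-(\Delta u)_iu_j-(\Delta u)_ju_i-4u_{ij}\Delta u+2\Delta(u_iu_j)-\tfrac12(|\nabla u|^2)_{ij}+\tfrac14(u\Delta u)_{ij}.
\]
Let $i,j\in\{1,2\}$. On the plane $x_3=0$ we have $u=u_i=\Delta u=0$, $\Delta(u_iu_j)=2\phi_i\phi_j$ and $|\nabla u|^2=\phi^2$. So $Z_{ij}=-T_{ij}$ on that plane.

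At a point $x^0\notin\Lambda$ of the $x_1$ axis, writing $z=x_1^0-y$, we find
\[
T_{11}-T_{22}=3\Big[\int|z|^{-1}d\nu\int|z|^{-3}d\nu-\Big(\int z|z|^{-3}d\nu\Big)^2\Big].
\]
This is positive by the Cauchy--Schwarz inequality, since $\nu$ is not a point mass. Take $h=\eta\,(dx_1^2-dx_2^2)$, with $\eta\geq0$ a nonzero bump function supported close to $x^0$. Then the first derivative in (\ref{var}) is positive and the second is negative.

The eigenvalue $\lambda_1(L_g)=0$ is simple, with constant eigenfunction. Its derivative along $g_t$ is therefore the first quantity in (\ref{var}) divided by $\mu_g(M)$. So for small $t>0$ we have $Y(M,g_t)>0$ and $E_{g_t}(w)<0$. Thus $\lambda_1(P_{g_t})<0$, and condition NN fails because $w$ has zeros. The last assertion of Proposition \ref{ex} follows from Corollary \ref{cor1}.\qed

\end{document}
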